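\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{hypothesis}{Satisfiability Hypothesis}

\title{Optimal Inapproximability of PCA with Outliers}
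\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how well one can approximate principal component analysis (PCA) when a prescribed number of columns may be discarded as outliers. Bhaskara and Kumar showed that an algorithm with no slack in this number must inflate the dimension by some polynomial factor, if a conjecture about dense subgraphs holds. We remove the conjecture and find the right exponent, assuming only that 3SAT needs time $2^{N^{1-o(1)}}$. For every $\eps>0$, no polynomial time algorithm can tell a $d\times n$ matrix in which some $r$ columns have rank at most $d^\eps$ from one in which every $r^\eps$ columns span $\R^d$. Thus, as a function of $d$, the ratio obtained by returning the whole space is essentially the best possible. The same reduction gives the optimal $n^{1-\eps}$ hardness for Minimum $k$-Union on $n$ elements. The proof encodes a satisfying assignment as a line over a skew field, and decodes it using the polynomial Freiman--Ruzsa theorem.
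\end{abstract}

\section{Introduction}
Fitting a low dimensional subspace to data is easy when every point can be trusted, since the singular value decomposition gives the optimum. A handful of corrupted points can move this optimum arbitrarily far. The natural remedy is to let the algorithm ignore some points, and the resulting problem is NP-hard.

For clustering, outliers can often be handled at the cost of a constant factor. For PCA, the known worst-case algorithms return a larger subspace and also discard extra points. We ask what can be done when the budget of discarded points is strict. The answer turns out to be: essentially nothing.

\paragraph{The problem.} The input is a $d\times n$ matrix $A$ and integers $k,m$. We must delete at most $m$ columns and choose a $k$-dimensional subspace, minimizing the sum of squared distances from the remaining columns to the subspace. An algorithm has a \emph{multiplicative guarantee} if its error is at most some finite factor times this optimum. It may be allowed a subspace of dimension larger than $k$. Our lower bounds hold when the optimum is zero, so they apply to every such factor and to every norm.

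\subsection{Background and related work}
Bhaskara and Kumar~\cite{BK} obtain a $(1+\eps)$ approximation to the error with $(1+\del)m$ outliers and dimension $O(k\eps^{-6}(\log(n/m)+1/\del))$. Other algorithms need structure in the data~\cite{HM,DP}, discard extra points~\cite{GSSV}, or take time exponential in the dimension~\cite{SFGP}.

On the hardness side, a reduction of Hardt and Moitra~\cite{HM} rules out constant factors in the dimension under the small set expansion conjecture. For $\del=0$, it is shown in~\cite{BK} that dimension $kn^{c}$ is hard to achieve for some $c>0$, provided that the smallest $r$-edge subgraph problem is hard to approximate within a polynomial factor. That proviso is their Conjecture~1, and it is open.

\paragraph{Dense subgraphs and small unions.} The hypergraph version of the smallest $r$-edge subgraph problem is Minimum $k$-Union: choose a given number of sets from a list so that their union is smallest. Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM} approximate it within the power $1/4+\eps$ of the number of sets. They show that a conjecture on planted random hypergraphs rules out non-trivial ratios in terms of the number of elements. Applebaum~\cite{App} obtained polynomial hardness for densest subhypergraph from local pseudorandom generators. Both are average-case assumptions.

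The published bounds from worst-case assumptions that we know of are weaker. Manurangsi~\cite{Man} proved a ratio $n^{1/\polylog\log n}$ for dense subgraphs under the exponential time hypothesis (ETH). Even for label cover, the subexponential reduction of Dinur~\cite{Din} gives a ratio $n^{\alpha}$ only against running times whose exponent is bounded in terms of $\alpha$. Hair and Sahai~\cite{HS} recently proved nearly linear NP-hardness for the minimum distance of a code. That result concerns a single linear dependency among the chosen columns, whereas we need almost all of them to be redundant.

\paragraph{The assumption.} We use the following worst-case hypothesis, which goes back to Stearns and Hunt~\cite{SH}.

\begin{hypothesis}
There is no $\del>0$ such that 3SAT on $N$ clauses can be decided in time $2^{O(N^{1-\del})}$.
\end{hypothesis}

It is weaker than ETH. The distinction matters, as a refutation of ETH has recently been announced; see~\cite{MIT}.

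\subsection{Our results}
Our main result is an unconditional reduction.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $\del>0$ and a deterministic algorithm with the following behavior. Given a 3CNF formula with $N$ clauses, it runs in time $2^{O(N^{1-\del})}$ and outputs an integer $d\times n$ matrix $A$ and an integer $r\le n$, with $n\le d^{O(1)}$, such that:
\begin{quote}
YES: if the formula is satisfiable, some $r$ columns of $A$ have rank at most $d^\eps$.\\
NO: otherwise, every set of at least $r^\eps$ columns of $A$ spans $\R^d$.
\end{quote}
\end{theorem}

Setting $k=\lfloor d^\eps\rfloor$ and $m=n-r$ gives the following.

\begin{corr}\label{cor:pca}
Assume the Satisfiability Hypothesis and fix $\eps>0$. No polynomial time algorithm for PCA with outliers has a multiplicative guarantee while returning a proper subspace of $\R^d$. This holds even if $k\le d^\eps$, and even if the algorithm needs to keep only $(n-m)^\eps$ columns. In particular, the dimension cannot be approximated within a factor $d^{1-\eps}$.
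\end{corr}

This gives the polynomial lower bound of~\cite{BK} without their conjecture, and with the best exponent of $d$. Their padding remark applies here too. Appending copies of a new coordinate vector makes the outliers a small fraction of the columns, and the factor $d^{1-\eps}$ remains hard for algorithms that discard at most $m$ columns.

The reduction goes through set systems, so we also get an optimal bound there.

\begin{theorem}\label{thm:union}
For every $\eps>0$ there are $\del>0$ and a deterministic $2^{O(N^{1-\del})}$ time reduction from 3SAT with the following output: an integer $r$ and a list of $\poly(n)$ subsets of $[n]$, possibly repeated, each of size $\polylog(n)$. In the YES case, some $r$ of the sets have a union of size at most $n^\eps$. In the NO case, every $r^\eps$ of the sets cover at least half of $[n]$.
\end{theorem}

\paragraph{Technique.} Our instances have size $2^{O(S)}$, and the planted solution is a subspace of dimension about $S$ over $\F_2$. Such a subspace can hold about $S^2$ bits, so it can encode an assignment to $N=S^{1+\Omega(1)}$ clauses. The difficulty is to test it. A cheating solution may be an arbitrary set that is polynomially larger than the planted one, with an exponent as large as we like.

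There are four steps. Section~\ref{sec:tensor} turns the formula into a gap problem about the rank of tensors with polynomial entries. Section~\ref{sec:skew} expresses that problem by a \emph{bounded} number of containments between subspaces over a skew field. Section~\ref{sec:finite} realizes the skew field by matrices, and shows that containments holding up to a small linear rank error must hold exactly. Section~\ref{sec:sets} passes from subspaces to arbitrary sets.

We borrow several ideas. Rank gaps from moment matrices appear in~\cite{KS,GRT}. The folded Wronskian comes from work on subspace designs and dimension expanders~\cite{GK,FG}. Lemma~\ref{lem:bw} is a noncommutative form of the Berlekamp--Welch argument, as used in~\cite{PS}. The pole argument in Lemma~\ref{lem:diff} is in the spirit of~\cite{Abr}. The last step combines correlation rounding~\cite{BRS} with the polynomial Freiman--Ruzsa theorem~\cite{GGMT}.

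\paragraph{Open problems.} Our reduction takes subexponential time, so we do not prove NP-hardness. Our sets have more than two elements, so Conjecture~1 of~\cite{BK} itself remains open. Finally, the ratio we prove is optimal in terms of $d$, but it is only a small power of $n$. We do not know the right exponent of $n$.

\section{Notation and preliminaries}
\paragraph{Parameters.} Fix an integer $c\ge2$, which will be the gap, and put
\[ g=3c+3,\qquad g'=(c+1)(g+3),\qquad \nu=3g'+1,\qquad \mu=\nu+2+3c . \]
Thus $\nu+g=\mu+1$. Let $\Phi$ be a formula with $N$ clauses, where $N$ is large. Take the least $e$ for which $\ell=2^e-1$ and $t=\lfloor\ell/e\rfloor$ satisfy $t^{\mu+1}\ge N$. Let $\F$ be the field with $2^e$ elements and let $\gamma$ generate $\F^*$. Put $s=\ell^\mu$ and $S=es$. Then
\begin{equation}\label{eq:size}
t=o(\ell)\qquad\text{and}\qquad S\le N^{\mu/(\mu+1)}\polylog(N).
\end{equation}
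Hidden constants may depend on $c$, but never on $N$.

\paragraph{Subspaces.} Write $\dist(V,W)=\dim(V+W)-\dim(V\cap W)$. The \emph{defect} of $V$ under an operator $A$ is $\partial_A(V)=\dim(V+AV)-\dim V$. Both $\partial_{AB}$ and $\partial_{A+B}$ are at most $\partial_A+\partial_B$. Moving $V$ by distance $x$, or $A$ by rank $x$, changes the defect by $O(x)$.

\paragraph{A skew field.} Let $R$ be the ring of Laurent polynomials over $\F$ in $\mu$ \emph{pairs} of variables $(X_p,Z_p)$. We impose $Z_pX_p=\gamma X_pZ_p$, and variables from different pairs commute. The two variables of a pair are \emph{partners}. Comparing leading terms shows that $R$ has no zero divisors.

The $\ell$-th powers of the variables are central. Let $K$ be the field they generate over $\F$, and let $\cD$ be the $K$-span of $R$. It is a finite dimensional domain, hence a skew field. The monomials with exponents in $[0,\ell)$ form a $K$-basis. Subspaces over $\cD$ are right subspaces, and matrices act on the left.

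For a variable $Y$, the automorphism $\phi_Y$ multiplies $Y$ by $\gamma$ and fixes the other variables. It is conjugation by the partner of $Y$ or by its inverse. We write $\phi^\alpha=\prod_Y\phi_Y^{\alpha_Y}$. An element is \emph{free of $Y$} if $\phi_Y$ fixes it. The \emph{components} of an element in a set of variables are its projections to the joint eigenspaces of their $\phi_Y$. Their degrees are defined modulo $\ell$. If $\sum_jq_jY^j=0$, where the $q_j$ are free of $Y$ and $j$ ranges over at most $\ell$ consecutive integers, then all $q_j$ vanish. So identities of small degree are identities of formal polynomials.

Let $R_h$ be the $\F$-span of the monomials with all exponents in $[-h,h]$. An element has \emph{height} at most $h$ if it equals $E^{-1}P$ with $E,P\in R_h$. Given $E,P\in R_h$ with $E\neq0$, there are $E',P'\in R_{O(h)}$ with
\begin{equation}\label{eq:ore}
E'P=P'E,\qquad E'\ne0,
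\end{equation}
because for $h'=4\mu h$ we have $2\dim R_{h'}>\dim R_{h'+h}$. Hence any bounded number of field operations increases height by a bounded factor.

The next lemma records Galois descent and the folded Wronskian in the form we need.

\begin{lemma}\label{lem:galois}
Let $\cE$ be $\cD$ or its commutative subfield $K(X)=K(X_1,\dots,X_\nu)$. Let $\cY$ be a set of variables of $\cE$.
\begin{enumerate}
\item[(a)] Let $L$ be a finite dimensional space over $\cE$ with commuting additive maps $\psi_Y$, $Y\in\cY$. Suppose $\psi_Y(vf)=\psi_Y(v)\phi_Y(f)$ and $\psi_Y^\ell=1$. Then $L$ has a basis fixed by every $\psi_Y$.
\item[(b)] Suppose $f_1,\dots,f_j\in\cE^I$ are independent over the subfield of elements free of $\cY$. Then the vectors $(\phi^\alpha f_i)_\alpha$, indexed by $\alpha\in\mathbb{N}^\cY$ with $|\alpha|<j$, are independent over $\cE$.
\end{enumerate}
\end{lemma}
\begin{proof}
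(a) The $\psi_Y$ are simultaneously diagonalizable over $\F$. A joint eigenvector becomes fixed after multiplication by a suitable monomial.

(b) Let $L_a=\{x\in\cE^j:\sum_i\phi^\alpha(f_i)x_i=0\text{ for all }|\alpha|\le a\}$. We have $\dim L_0<j$. If $L_{a+1}=L_a$, then $L_a$ is invariant under every $\phi_Y^{-1}$. By (a) it is spanned by vectors free of $\cY$, so it is zero. Thus the dimensions drop until they reach zero, and $L_{j-1}=0$.
\end{proof}

\section{A rank gap for tensors}\label{sec:tensor}
We first rewrite $\Phi$ as polynomial equations, each of which looks along one axis. We then take tensor powers along each axis separately. These are far smaller than the tensor power of the whole assignment.

\subsection{Equations along axes}
An \emph{axis system} has unknown polynomials $a=(a_0,a_1,\dots)$ in $X_1,\dots,X_\nu$, with individual degrees less than a bound $t'=O(t)$. For each $i\le\nu$ it has a list of \emph{$i$-equations}. To state one, view the $a_j$ as polynomials in $X_i$, and set to zero a linear or quadratic form in their coefficients. The coefficients of this form are polynomials over $\F$ of degree $O(t)$ in the other variables.

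\begin{lemma}\label{lem:axis}
In polynomial time we can build an axis system with $O(et^{g+1})$ unknowns. If $\Phi$ is satisfiable, it has a nonzero solution over $\F$. Otherwise it has only the zero solution, over every field containing $\F$.
\end{lemma}
\begin{proof}
Fix $\Xi\subseteq\F$ of size $t$. Pad $\Phi$ to $t^{\nu+g}$ clauses and put $t^g$ of them at each point of the grid $\Xi^\nu$. The occurrences of variables are then indexed by $\Xi^\nu\times[3t^g]$. Let $\sigma$ permute cyclically the occurrences of each variable. By Bene\v{s} routing~\cite{Ben}, $\sigma$ is a composition of $2\nu+1$ permutations, each changing one of the $\nu+1$ coordinates. They can be found in polynomial time.

Give each occurrence an unknown $y$ with $y^2=y$. Express a clause $\lambda_1\vee\lambda_2\vee\lambda_3$ as $(1+\lambda_1)(1+\lambda_2)=w$ and $w(1+\lambda_3)=0$, with a new unknown $w$. Use one copy of the $y$'s per routing stage to say that they are invariant under $\sigma$. This system is solvable exactly when $\Phi$ is satisfiable. It has $O(t^g)$ unknowns per grid point. Each equation lies on an axis-parallel line, with $O(t^{g+1})$ equations per line.

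Represent the unknowns as the values on $\Xi^\nu$ of $O(t^g)$ polynomials with individual degrees less than $t$. Number the equations on each line in direction $i$, and interpolate the coefficients of the $j$-th ones over $\Xi^{\nu-1}$. This gives an expression, of degree at most two in the $X_i$-coefficients of the unknowns, which must vanish on $\Xi^{\nu-1}$. Equivalently, it must equal $\sum_{i'\ne i}h_{i'}\prod_{\xi\in\Xi}(X_{i'}-\xi)$ for new unknowns $h_{i'}$ of degree $O(t)$.

Next, write every unknown polynomial as $\sum_{j<e}\gamma^jb_j$. The $b_j$ are new unknowns, intended to have coefficients in $\F_2$. Homogenize all equations with an unknown $a_0$, and add linear equations saying that $a_0$ is constant. Finally, for each of the new unknowns $b=b^{(0)}$, add unknowns $b^{(1)},\dots,b^{(\nu)}$ and the equations
\[ b^{(i)}=b^{(i-1)}(X_1,\dots,X_i^2,\dots,X_\nu),\qquad b^2=a_0\,b^{(\nu)}. \]
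Comparing coefficients turns these into $i$-equations and $1$-equations.

A satisfying assignment gives a solution with $a_0=1$, since $b(X)^2=b(X_1^2,\dots,X_\nu^2)$ over $\F_2$. Any solution with $a_0\ne0$ can be rescaled to give a satisfying assignment. If $a_0=0$, the last equations force every unknown to vanish.
\end{proof}

\subsection{Tensor powers along axes}
In this subsection $\phi_i=\phi_{X_i}$, and $K_i\subseteq K(X)$ is the subfield fixed by $\phi_i$. For a vector $a$ of polynomials, let $a^\square$ list the shifts $\phi^\beta a$ for $\beta\in\{0,\dots,c\}^\nu$. Let $a^{[i]}$ list the $X_i$-coefficients of the shifts with $\beta_i=0$. We index $a^{[i]}$ by a set $\cW$ of size $O(et^{g+2})\le t^{g+3}$. There is an evident matrix $\ev_i$ over $\F[X_i]$ with $\ev_ia^{[i]}=a^\square$.

We consider tensors $\Lambda_i\in(K_i^\cW)^{\otimes(c+1)}$, for $i\le\nu$, subject to three conditions.
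\begin{enumerate}
\item[(T1)] Each $\Lambda_i$ is symmetric.
\item[(T2)] The tensor $\Lambda=\ev_i^{\otimes(c+1)}\Lambda_i$ is the same for all $i$.
\item[(T3)] Contracting $\Lambda_i$ with the form of any $i$-equation gives zero.
\end{enumerate}
These are linear equations in the entries, with coefficients in $\F[X]$ of degree $O(t)$. The \emph{rank} of $\Lambda_i$ is its rank as a $\cW\times\cW^c$ matrix. A nonzero solution $a$ of the axis system gives the rank one tensors $\Lambda_i=(a^{[i]})^{\otimes(c+1)}$, which satisfy all three conditions.

\begin{lemma}\label{lem:tensor}
Suppose $\Phi$ is unsatisfiable. If the $\Lambda_i$ satisfy (T1)--(T3) and have rank at most $c$, then they are all zero.
\end{lemma}
\begin{proof}
Let $\cV_i\subseteq K_i^\cW$ be the column space of $\Lambda_i$. By symmetry, $\Lambda_i\in\cV_i^{\otimes(c+1)}$. For $y\in\cV_i$, slice the vector $\ev_iy$ according to $\beta_i$. It has the form $(f,\phi_if,\dots,\phi_i^cf)$, where $y$ lists the $X_i$-coefficients of $f$. By Lemma~\ref{lem:galois}(b), $\ev_i$ takes a basis of $\cV_i$ to vectors independent over $K(X)$. These therefore form a basis of the column space $\cV$ of $\Lambda$.

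Define $\psi_i$ on $\cV$ by $\psi_i(\ev_i(y)\lambda)=\ev_i(y)\phi_i(\lambda)$ for $y\in\cV_i$ and $\lambda\in K(X)$. Its fixed vectors are $\ev_i\cV_i$, and
\begin{equation}\label{eq:shift}
(\psi_iv)_{\beta+e_i}=\phi_i(v_\beta)\qquad\text{whenever }\beta_i<c.
\end{equation}
We check that these maps commute. By \eqref{eq:shift}, $\psi_i\psi_{i'}v-\psi_{i'}\psi_iv$ vanishes wherever $\beta_i,\beta_{i'}\ge1$. By Lemma~\ref{lem:galois}(b), a combination of at most $c$ vectors of the form $(f,\phi_if,\dots,\phi_i^cf)$ is zero once its last $c$ slices are zero. Apply this in direction $i$ to the part with $\beta_{i'}\ge1$, and then in direction $i'$. The difference is zero.

By Lemma~\ref{lem:galois}(a), $\cV$ has a basis fixed by all $\psi_i$. By \eqref{eq:shift} it has the form $f_1^\square,\dots,f_j^\square$, with $j\le c$. Since $f_l^\square\in\ev_i\cV_i$ for every $i$, each $f_l$ is a vector of polynomials over $K$ with individual degrees less than $t'$. Moreover, the $f_l^{[i]}$ form a basis of $\cV_i$. The coordinates of $\Lambda$ and of every $\Lambda_i$ in these bases are the same, so they lie in $\bigcap_iK_i=K$. They define a linear functional on the forms of degree $c+1$ in $K[x_1,\dots,x_j]$.

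Substitute $a=\sum_lx_lf_l$ in the axis system and compare coefficients of monomials in $X$. We get linear and quadratic forms in $x$ over $K$. By (T3), our functional vanishes on their multiples. By Lemma~\ref{lem:axis}, they have no common nonzero root over the algebraic closure of $K$. Macaulay's bound (see~\cite{Laz}) says that forms of degree at most two in $j$ variables with no such root generate all forms of degree at least $j+1$. So the functional is zero.
\end{proof}

\section{Subspaces over a skew field}\label{sec:skew}
There are polynomially many equations in (T1)--(T3). We now pack each tensor into one element of $\cD$ and replace these equations by boundedly many.

\subsection{Difference equations}
Call the first $\nu$ pairs the \emph{data pairs}. The next two are the \emph{helper pairs}, written $(T,T^*)$ and $(T',T'^*)$. The remaining $3c$ pairs are \emph{spare}.

Among $Z_1,\dots,Z_\nu$, designate $g+3$ \emph{row variables}, $c(g+3)$ \emph{column variables} and $2g'+1$ \emph{index variables}. Identify $w\in\cW$ with a monomial $Z^w$ in the row variables, and $\omega\in\cW^c$ with a monomial $Z^\omega$ in the column variables, using exponents in $[0,t)$. Pad with zero entries so that all these monomials are used, and add the vanishing of the new entries to our linear equations. Encode $\Lambda_i$ by
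\[ \Gamma_i=\sum_{w,\omega}Z^w\,(\Lambda_i)_{w,\omega}\,Z^\omega . \]
Let $h=O(t)$ exceed $t$ and the individual degrees of the intended tensors. For each data variable $Y$, the encoding allows a set $\Sigma_{i,Y}$ of degrees in $\Gamma_i$. This set is $\{0\}$ for $X_i$ and the index variables, $[0,t)$ for the row and column variables, and $[0,h)$ otherwise.

Let $z$ list the partners of the row and column variables, and let $y$ list the other variables among $X_1,\dots,X_\nu$. Let $\cY_0$ consist of $z$ and the row and column variables. Write $\Gamma_i=\sum_M M\,\Gamma_{i,M}(y)$, where $M$ runs over the products $Z^wz^\beta Z^\omega$.

Comparing coefficients of $z$ turns our linear equations into equations $\sum_{i,M}f_{j,i,M}(y)\Gamma_{i,M}=0$. They have at most $\nu t^{g'}h^{g'}\le t^{2g'+1}$ unknowns. Keep a maximal independent subset, and number it by distinct monomials $Z^{(j)}$ in the index variables, with exponents in $[0,t)$. Put
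\[ F_i=\sum_jZ^{(j)}\sum_Mf_{j,i,M}(y)M^{-1}\ \in R_{O(t)} . \]
For $\Gamma_i$ with the allowed degrees, (T1)--(T3) now say exactly that \emph{the component of $\sum_iF_i\Gamma_i$ of degree zero in $\cY_0$ vanishes.}

For a set $\Sigma$ of integers, let $\Delta_\Sigma(T)=\prod_{j\in\Sigma}(\gamma^jT-1)$. Our system has the unknowns $\Gamma_i$, unknowns $Q_{i,Y}$ and $Q_0$, and one further unknown $Q'$ for each $Q\in\{Q_{i,Y},Q_0\}$. Its equations are
\begin{align}
\phi_Y\Gamma_i&=\Gamma_i &&\text{for each helper variable }Y,\label{eq:free}\\
(T\phi_Y-1)\,Q_{i,Y}&=\Delta_{\Sigma_{i,Y}}(T)\,\Gamma_i &&\text{for each data variable }Y,\label{eq:supp}\\
\prod_{Y\in\cY_0}(T\phi_Y-1)\,Q_0&=\frac{\Delta_{(-h,h)}(T)^{|\cY_0|}}{T-1}\sum_iF_i\Gamma_i,\label{eq:coef}\\
(T'\phi_T-1)\,Q'&=\Delta_{[0,h')}(T')\,Q &&\text{for each }Q.\label{eq:poly}
\end{align}
Here $h'=O(t)$ exceeds the degrees in $T$ of the multipliers in \eqref{eq:supp} and \eqref{eq:coef}.

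\paragraph{Note.} On a component of degree $j$ in $Y$, the operator $T\phi_Y-1$ is multiplication by $\gamma^jT-1$. So the operators on the left are injective. If $\Phi$ is satisfiable, the intended $\Gamma_i$ extend to a solution in $R_{O(t)}$, since on every nonzero component the required division is exact. The purpose of \eqref{eq:poly} is to force $Q$ to be a polynomial in $T$.

Call an element $G$ \emph{tame} if $EG=\sum_jP_jb_j$ for some $E\ne0$, where $E,P_j\in R_{\ell/100}$ and the $b_j$ are free of the helper variables.

\begin{lemma}\label{lem:diff}
Consider a nonzero solution of \eqref{eq:free}--\eqref{eq:poly} in $\cD$ whose entries are tame and free of the spare variables. Then the $\Gamma_i$ encode tensors that satisfy (T1)--(T3) and are not all zero.
\end{lemma}
\begin{proof}
By injectivity, some $\Gamma_i$ is nonzero. For the same reason, each $Q$ is free of $T',T^*,T'^*$, and each $Q'$ is free of $T^*,T'^*$.

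Fix $Q$, and write $EQ'=\sum_jP_jb_j$. Take a component in $T^*,T'^*$ on which $E$ is nonzero, and multiply on the left by a monomial. We may thus assume that $E$ and the $P_j$ do not involve $T^*,T'^*$. Now $T$ and $T'$ commute with all elements under discussion.

Let $Q^{(a)}$ be the component of $Q$ of degree $a$ in $T$, where $|a|<\ell/2$. By \eqref{eq:poly},
\[ Q'=\Delta_{[0,h')}(T')\sum_a\frac{Q^{(a)}}{\gamma^aT'-1}. \]
Write $E=\sum_{|j|\le\ell/100}E_j(T')T^j$. If the residue $b$ has $|b|>\ell/100$, then $EQ'$ has no component of degree $b$ in $T$. Hence
\begin{equation}\label{eq:pole}
\sum_j\frac{E_j(T')\,T^jQ^{(b-j)}}{\gamma^{b-j}T'-1}=0 .
\end{equation}
After clearing denominators, the exponents of $T'$ span fewer than $\ell$ values. So this is an identity of formal rational functions in $T'$.

Suppose $Q^{(a)}\ne0$ with $|a|>\ell/50$. Choose $j$ so that $E_j$ vanishes to the least order at $T'=\gamma^{-a}$, and take $b=a+j$. The $j$-th term is the only one in \eqref{eq:pole} whose denominator vanishes at that point. It therefore has strictly smaller order than all the others, which is impossible. So $Q$ is a Laurent polynomial in $T$ with exponents in $[-\ell/50,\ell/50]$ and coefficients free of $T$.

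It follows that \eqref{eq:supp} and \eqref{eq:coef} are formal identities in $T$. Take the component of \eqref{eq:supp} of degree $j$ in $Y$ and set $T=\gamma^{-j}$. This shows that $\Gamma_i$ has only the allowed degrees. Next take the component of \eqref{eq:coef} of degree zero in $\cY_0$. The left side is divisible by $(T-1)^{|\cY_0|}$, while the multiplier on the right vanishes at $1$ only to order $|\cY_0|-1$. So that component of $\sum_iF_i\Gamma_i$ is zero.
\end{proof}

\subsection{From equations to containments}
The instance we eventually build can only ask for a small subspace. A subspace determines its vectors only up to right scalars, and these scalars interfere with the maps $\phi_Y$. To remove them, we include many copies of the solution, written on different pairs of variables. Copies that do not use a given pair then fix the normalization for that pair.

Let $(G_u)$ list the unknowns of \eqref{eq:free}--\eqref{eq:poly}. A \emph{placement} is an injection $\pi:[\nu+2]\to[\mu]$. It acts by moving pair $p$ to pair $\pi(p)$. Let $\cI$ be the set of \emph{coordinates} $(\pi,u,\alpha)$, where $\alpha$ assigns a number in $\{0,\dots,c\}$ to each data and helper variable. The intended value of this coordinate is $\pi(\phi^\alpha G_u)$. For each $\pi$, every equation of the system becomes a linear relation among the coordinates with placement $\pi$, with left coefficients in $R_{O(t)}$.

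We ask for a subspace $L_I\subseteq\cD^I$ for every $I\subseteq\cI$, and one more subspace $L_*\subseteq\cD^{c+1}$. These are the \emph{blocks}. They must satisfy the following containments.
\begin{enumerate}
\item[(C1)] For $I'\subseteq I$, the projection of $L_I$ lies in $L_{I'}$.
\item[(C2)] Every permutation $\sigma$ of the pairs maps $L_I$ into $L_{\sigma I}$. Here $\sigma$ acts on the entries, and sends the coordinate $(\pi,u,\alpha)$ to $(\sigma\pi,u,\alpha)$.
\item[(C3)] Let $Y$ be a variable. In each coordinate of $I$ whose placement uses the pair of $Y$, increase by one the entry of $\alpha$ corresponding to $Y$. If the resulting set $I'$ lies in $\cI$, then $\phi_Y(L_I)\subseteq L_{I'}$.
\item[(C4)] Fix $\pi$ and $i$. Let $I$ consist of the coordinates of $\Gamma_i$ with placement $\pi$ and with $\alpha$ supported on the row variables. Then $\phi_{\pi(Y)}(L_I)\subseteq L_I$ for every column variable $Y$.
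\item[(C5)] If $F$ is one of the linear relations above and its coordinates lie in $I$, then $(Fv)e_j\in L_*$ for every $v\in L_I$ and every standard basis vector $e_j$.
\end{enumerate}
Since $\phi_Y$ is inner, $\phi_Y(L)$ is the image of $L$ under left multiplication by a monomial. So there are boundedly many containments, each of the form $A\sigma(L)\subseteq L'$, with $A$ a matrix over $R_{O(t)}$ and $\sigma$ a permutation of the pairs.

\begin{lemma}\label{lem:lines}
There is a constant $\del_0>0$ for which the following holds. Suppose $\Phi$ is unsatisfiable. Suppose the blocks satisfy (C1)--(C5), have dimension at most $c$, and have bases with entries of height at most $\del_0\ell$. Then $L_\cI=0$.
\end{lemma}
\begin{proof}
Suppose $L_\cI\ne0$. For $J\subseteq[\mu]$, let $I(J)$ be the set of coordinates whose placement avoids $J$, and write $L(J)=L_{I(J)}$. By (C2), its dimension depends only on $|J|$. By (C3), it is invariant under $\phi_Y$ for $Y$ in a pair from $J$.

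\begin{claim}
If $|J|<2c$, the projection $L(J)\to L(J\cup\{p\})$ is injective for every $p$.
\end{claim}
For $J'\supseteq J$, let $N(J')$ be the kernel of the projection of $L(J)$ to $I(J')$. It grows with $J'$, and its dimension depends only on $|J'|$. So for some $j\le|J|+c$, the dimension is the same at sizes $j$ and $j+1$. Two sets of size $j$ that differ by one exchange then have the same kernel, namely that of their union. Hence all sets $J'\supseteq J$ of size $j$ or $j+1$ have the same kernel. Since $j\le3c$, the sets $I(J')$ with $|J'|=j$ cover $I(J)$. So this kernel is zero, which proves the claim.

Thus $\dim L(J)$ is nondecreasing for $|J|\le2c$, and lies between $1$ and $c$. Choose $J$ with $|J|\le2c-2$ such that $L=L(J)$ projects bijectively onto $L(J\cup\{p,p'\})$ for all $p,p'$. For $Y$ in pair $p$, pull back the action of $\phi_Y$ on $L(J\cup\{p\})$ to a map $\psi_Y$ on $L$. Any two of these maps commute, as one sees in $L(J\cup\{p,p'\})$.

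Let $L^0$ be the set of vectors fixed by all $\psi_Y$. It spans $L$, by Lemma~\ref{lem:galois}(a), and it is preserved by the permutations that fix $J$ pointwise. For $b\in L^0$, the entry $b_{\pi,u,\alpha}$ is free of all variables in pairs not used by $\pi$.

\begin{claim}
For $b\in L^0$ we have $b_{\pi,u,\alpha+e_Y}=\phi_{\pi(Y)}(b_{\pi,u,\alpha})$ whenever both entries exist.
\end{claim}
Suppose this fails. Choose placements $\pi_0,\dots,\pi_c$ avoiding $J$ that agree with $\pi$, except that they send the pair of $Y$ to $c+1$ distinct pairs. There are enough spare pairs for this. By symmetry, for each $j$ the identity fails at $\pi_j$ for some $b^j\in L^0$.

Let $I=\{(\pi_j,u,\alpha+e_Y):0\le j\le c\}$. Obtain $I^j$ from $I$ by replacing its $j$-th element with $(\pi_j,u,\alpha)$. Project $b^j$ to $I^j$ and apply $\phi_{\pi_j(Y)}$. By (C1) and (C3), the result lies in $L_I$. It differs from the projection of $b^j$ to $I$ in the $j$-th entry and nowhere else. So $L_I$ contains all $c+1$ basis vectors, a contradiction. This proves the claim.

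Take a nonzero $b\in L^0$ and a placement $\pi$ on which it is nonzero. After renaming the pairs, $\pi$ is the identity. Put $G_u=b_{\pi,u,0}$. By the second claim, $b_{\pi,u,\alpha}=\phi^\alpha G_u$, so the $G_u$ are not all zero. They satisfy \eqref{eq:free}--\eqref{eq:poly}, since otherwise (C5) would give $\dim L_*=c+1$. They are free of the spare variables.

They are also tame. Indeed, a vector of $L$ is determined by its entries whose placements avoid both helper pairs. By Gaussian elimination on the given basis, every entry is a left linear combination of those, with coefficients of height $O(\del_0\ell)$. Bring these to a common denominator using \eqref{eq:ore}, and take $\del_0$ small.

By Lemma~\ref{lem:diff}, we obtain tensors $\Lambda_i$ satisfying (T1)--(T3), not all zero. By Lemma~\ref{lem:tensor}, some $\Lambda_i$ has $c+1$ independent columns $\omega$. They contain an invertible square submatrix. So the elements $f_\omega=\sum_wZ^w(\Lambda_i)_{w,\omega}$ are independent over the elements of $\cD$ free of the row variables.

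Let $I$ be as in (C4). Then $L_I$ contains $(\phi^\alpha\Gamma_i)_\alpha$, and therefore also its components in the column variables. These are the vectors $(\phi^\alpha f_\omega)_\alpha Z^\omega$. Lemma~\ref{lem:galois}(b) now gives $\dim L_I>c$, a contradiction.
\end{proof}

\section{Almost invariant subspaces}\label{sec:finite}
We now move to finite dimensions. Let $U$ be the space of functions $(\F^*)^\mu\to\F$, so that $\dim_\F U=s$. Let $\hat X_p$ multiply a function by $x_p$, and let $\hat Z_p$ substitute $\gamma x_p$ for $x_p$. This extends to a homomorphism $F\mapsto\hat F$ from $R$ to $\mathrm{End}(U)$. The monomials with exponents in $(-\ell/2,\ell/2)$ map to a basis of $\mathrm{End}(U)$. A permutation $\sigma$ of the pairs is realized by conjugating with the operator $\hat\sigma$ that permutes the arguments of a function.

A \emph{window} is the spectral projection of some $\hat Y$ onto the eigenvalues $\gamma^j$, with $j$ in a cyclic interval. Each eigenspace has dimension $s/\ell$. A monomial in which the partner of $Y$ has exponent $j$ shifts the eigenvalue index by $\pm j$. In particular, for $F\in R_h$ and a window $\Pi$,
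\begin{equation}\label{eq:comm}
\rk(\hat F\Pi-\Pi\hat F)=O(hs/\ell).
\end{equation}

\paragraph{Proof outline.} We show that \eqref{eq:comm} has a converse. Any subspace of $U^I$ that is almost invariant under scalars and windows comes from a subspace of $\cD^I$. A nonzero element of $\cD$ of small height acts with almost full rank, so approximate containments become exact.

\subsection{Decoding}
In this subsection, dimensions are over $\F$ unless stated otherwise. The first lemma belongs to the line of work on almost invariant subspaces in~\cite{KP}.

\begin{lemma}\label{lem:round}
Let $V$ be an $\F_2$-subspace of a finite dimensional $\F$-space. There is an $\F$-subspace $W$ with $\dist(V,W)\le\E_{\lambda\in\F^*}\dist(V,\lambda V)$, where distances are over $\F_2$.
\end{lemma}
\begin{proof}
The function $f(W)=\E_\lambda\dist(W,\lambda V)$ is submodular on $\F_2$-subspaces, so its minimizers are closed under sums. The largest minimizer $W$ is then invariant under $\F^*$. Hence $\dist(W,V)=f(W)\le f(V)$.
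\end{proof}

\begin{lemma}\label{lem:corank}
If $0\ne E\in R_h$, then $\dim\ker\hat E=O(hs/\ell)$.
\end{lemma}
\begin{proof}
After multiplying by a monomial, write $E=\sum_\beta X^\beta E_\beta(Z)$ with all exponents in $[0,2h]$. Let $\beta$ be lexicographically largest with $E_\beta\ne0$. Suppose $\alpha\in[0,\ell-2h)^\mu$ and $E_\beta(\gamma^{\alpha_1},\dots,\gamma^{\alpha_\mu})\ne0$. Then $\hat Ex^\alpha$ has leading monomial $x^{\alpha+\beta}$, so these images are independent. By the Schwartz--Zippel lemma, at most $4\mu h\ell^{\mu-1}$ exponents $\alpha$ are excluded.
\end{proof}

\begin{lemma}\label{lem:quant}
For every $\rho>0$ there is $\eta>0$ such that the following holds for large $\ell$. If $W\subseteq U$ has $\partial_\Pi(W)\le\eta s$ for all windows $\Pi$, then $\dim W\le\rho s$ or $\dim W\ge(1-\rho)s$.
\end{lemma}
The proof is a Wronskian argument, given in Appendix~\ref{app:quant}.

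\begin{lemma}\label{lem:bw}
For every $\del\in(0,1/10)$ there is $\eta>0$ such that the following holds for large $\ell$. If $M\in\mathrm{End}(U)$ has $\rk(M\Pi-\Pi M)\le\eta s$ for all windows $\Pi$, then $\hat EM=\hat P$ for some $E,P\in R_{2\del\ell}$ with $E\ne0$.
\end{lemma}
\begin{proof}
For each variable $Y$, split the eigenvalues of $\hat Y$ into at most $2/\del$ intervals of length at most $\del\ell$. Let $M_Y=\sum_\Pi\Pi M\Pi$, summed over the corresponding windows. Then $\rk(M-M_Y)\le2\eta s/\del$. In the monomial basis, $M_Y$ involves the partner of $Y$ only with exponents in $[-\del\ell,\del\ell]$.

Requiring $\hat E(M-M_Y)=0$ for all $Y$ imposes at most $4\mu\eta s^2/\del$ linear conditions on $E$. Since $\dim R_{\del\ell}\ge\del^{2\mu}s^2$, there is a nonzero solution $E\in R_{\del\ell}$ when $\eta$ is small. Now $\hat EM=\hat EM_Y$ for every $Y$, so all exponents in $\hat EM$ lie in $[-2\del\ell,2\del\ell]$.
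\end{proof}

\subsection{The gap problem}
Number the blocks by $u$, with $u=0$ for the block $\cI$, and let $I_u$ be the index set of block $u$. Put $E_u=U^{I_u}$ and $E=\bigoplus_uE_u$, with projections $\pr_u$. From now on dimensions are over $\F_2$, so $U$ has dimension $S$ and $E$ has dimension $O(S)$.

\begin{lemma}\label{lem:gap}
For every $\theta>0$ there are $\eta>0$ and an explicit list $\cA$ of $O(\ell)$ operators on $E$, including the identity, with the following properties.
\begin{quote}
YES: if $\Phi$ is satisfiable, there is $V=\bigoplus_uV_u$ with $\dim V_u\le S$ for all $u$, with $\dim V_0\ge S/2$, and with $\partial_A(V)=o(S)$ for all $A\in\cA$.

NO: otherwise, no $\F_2$-subspace $W\subseteq E$ has $\dim\pr_uW\le(c+\frac12)S$ for all $u$, $\dim\pr_0W\ge\theta S$, and $\E_{A\in\cA}\,\partial_A(W)\le\eta S$.
\end{quote}
\end{lemma}
\begin{proof}
The list contains every scalar in $\F^*$ once. It also contains $\ell$ copies of each of the following boundedly many operators:
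\begin{itemize}
\item the projections $\pr_u$;
\item for each containment $A\sigma(L_u)\subseteq L_{u'}$, the map $\hat A\hat\sigma:E_u\to E_{u'}$, extended by zero;
\item for each variable, the windows of a fixed partition into $q$ nearly equal intervals, acting on every coordinate. Here $q$ is a large constant.
\end{itemize}

\paragraph{The YES case.} Let $v_I\in R_{O(t)}^I$ be the intended vector. Put $V_I=\hat v_IU$ and $V_*=0$. Since $v_\cI\ne0$, Lemma~\ref{lem:corank} gives $\dim V_0=(1-o(1))S$. Scalars, projections, and the maps from (C1)--(C3) and (C5) have defect zero. Windows have defect $o(S)$ by \eqref{eq:comm}.

For (C4), the intended $\Lambda_i$ has rank one. So $\Gamma_i=BB'$, where $B$ involves only $X$ and the row variables, and $B'\ne0$ involves only $X$ and the column variables. Taking $\pi$ to be the identity, $v_I=v'B'$ with $v'=(\phi^\alpha B)_\alpha$. By Lemma~\ref{lem:corank}, $V_I$ is within distance $o(S)$ of $\hat v'U$. The latter is invariant under the partners of the column variables, which commute with $v'$.

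\paragraph{The NO case.} Suppose $W$ exists. Fix a small $\del>0$. Below, ``small'' means at most an arbitrarily small constant times $S$. This is achieved by taking $q$ large and then $\eta$ small, depending on $\del$.

By Lemma~\ref{lem:round}, we may move $W$ by a small distance to make it an $\F$-subspace. As the projections have small defect, $W$ is close to $\bigoplus_uV_u$, where $V_u=\pr_uW$. Every window is within rank $O(S/q)$ of a sum of at most $q$ listed windows. So every window has small defect on every $V_u$.

Fix $u$ and order $I_u$. For $i\in I_u$, let $W_i\subseteq U$ consist of the $i$-th entries of those vectors in $V_u$ that vanish beyond $i$. The dimensions of the $W_i$ sum to $\dim V_u$, and each has defect at most that of $V_u$ under any window. By Lemma~\ref{lem:quant}, each $W_i$ is close to $0$ or to $U$. Let $I'_u$ be the set of indices of the second kind. The projection of $V_u$ to $U^{I'_u}$ has small kernel and cokernel. So $V_u$ is close to the image of a block matrix $M_u$ over $\mathrm{End}(U)$ whose rows in $I'_u$ form the identity. In particular $|I'_u|\le c$ for all $u$, and $I'_0\ne\emptyset$.

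The defect of the graph of an operator under $\Pi$ is the rank of their commutator. So Lemma~\ref{lem:bw} applies to every entry of $M_u$.

Write $M\sim a$ if $a=E^{-1}P$ with $E,P\in R_{O(\del\ell)}$ and $\rk(\hat EM-\hat P)=O(\del S)$. This relation respects sums and products, by \eqref{eq:ore}. For instance, let $M\sim E^{-1}P$ and $M'\sim E'^{-1}P'$, and choose $G\neq0$ and $G'$ with $GP=G'E'$. Then $\hat G\hat EMM'$ is close to $\hat G'\hat P'$, and $(GE)^{-1}G'P'$ is the product of the two fractions. The relation also respects permutations of pairs, and $\hat F\sim F$ for $F\in R_{O(t)}$. Finally, if $M\sim a$ and $\rk M=O(\del S)$, then $a=0$. Indeed, $\hat P$ then has rank $O(\del S)$, and Lemma~\ref{lem:corank} applies once $\del$ is small.

We thus have matrices $m_u$ over $\cD$ with $M_u\sim m_u$ entrywise, whose rows in $I'_u$ form the identity. Let $L_u$ be the column span of $m_u$, so that $\dim_\cD L_u=|I'_u|$.

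Consider a containment $A\sigma(L_u)\subseteq L_{u'}$, and put $B=\hat A\hat\sigma M_u\hat\sigma^{-1}$. Let $B'$ consist of the rows of $B$ in $I'_{u'}$. Since $\hat A\hat\sigma$ has small defect, $B-M_{u'}B'$ has small rank. By the previous paragraph, the corresponding matrix over $\cD$ is zero. That is, the containment holds exactly. For $2\del\le\del_0$, the $L_u$ contradict Lemma~\ref{lem:lines}.
\end{proof}

\section{From subspaces to sets}\label{sec:sets}
It remains to deal with solutions that have no linear structure. We use two results on entropy, which we measure in bits. For $\F_2^n$-valued random variables, let $d[P;Q]=\HH(P'+Q')-\frac12\HH(P)-\frac12\HH(Q)$, where $P',Q'$ are independent copies of $P,Q$. Let $U_W$ be uniform on the subspace $W$.

\begin{theorem}[Gowers, Green, Manners and Tao~\cite{GGMT}]\label{thm:pfr}
For any $P,Q$ there is a subspace $W$ with $d[P;U_W]\le11\,d[P;Q]$.
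\end{theorem}

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers; \cite{Tao}, in the form given in~\cite{GGMT}]\label{lem:bsg}
Let $P,Q$ be jointly distributed and let $Y=P+Q$. Then
\[ \E_{y\sim Y}\,d[(P\mid Y=y);(Q\mid Y=y)]\le3\,\mathbf{I}(P:Q)+2\HH(Y)-\HH(P)-\HH(Q). \]
\end{lemma}

\subsection{The set system}
Fix $\theta>0$, and apply Lemma~\ref{lem:gap} with $\theta/4$. A \emph{word of length at most $i$} is zero or a product of at most $i$ operators from $\cA$. Let $j_0$ and $\tau$ be large constants, chosen below. For each $x=(x_1,\dots,x_\tau)\in E_0^\tau$, we form the set
\[ T_x=\Big\{\Big(u,\ \pr_u\sum_{i\le\tau}w_ix_i\Big):\ u\text{ a block, }w_1,\dots,w_\tau\text{ words of length at most }j_0\Big\}. \]
There are $2^{O(S)}$ sets and elements, and each set has size $\poly(\ell)$. Put $r=2^{\lceil\tau S/2\rceil}$.

\begin{lemma}\label{lem:sets}
If $\Phi$ is satisfiable, some $r$ of the sets $T_x$ have a union of size at most $2^{2S}$. Otherwise, any collection of at most $2^{cS}$ elements contains $T_x$ for fewer than $2^{\theta\tau S}$ indices $x$.
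\end{lemma}

\paragraph{Proof outline.} A cheating solution is too large for Theorem~\ref{thm:pfr} to apply directly. We first condition so that a few coordinates of $x$ become nearly independent. We then add up more and more of them, until the entropy of the sum stops growing. At that point the doubling is tiny.

\begin{proof}
In the YES case, take $x\in V_0^\tau$. Each word has defect $o(S)$ on $V$. So for fixed $u$ and fixed words, the vector $\pr_u\sum_iw_ix_i$ lies in a subspace of dimension $S+o(S)$. The union has size at most $\poly(\ell)2^{S+o(S)}\le2^{2S}$.

Now suppose a collection of at most $2^{cS}$ elements contains $T_x$ for at least $2^{\theta\tau S}$ indices. Let $x$ be uniform over all these indices. Its coordinates are exchangeable, since permuting them does not change $T_x$. Let $\kappa=\eta'S$ for a small constant $\eta'$. Let $j_0=\lceil m_0c/\eta'\rceil$, where $m_0$ is the number of blocks, and put $b=2^{j_0}$. Constants hidden in $O(\kappa)$ below are absolute.

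\paragraph{Step 1: near independence.} The numbers $p_j=\HH(x_{j+1}\mid x_1,\dots,x_j)$ are nonincreasing, at most $cS$, and sum to at least $\theta\tau S$. Hence $p_j\ge\theta S/2$ for $j\le\theta\tau/(2c)$. If $\tau$ is large enough, some $j$ in this range has $p_j-p_{j+3b}\le\kappa/(3b)$.

Put $\zeta=(x_1,\dots,x_j)$, and divide the next $3b$ coordinates into three groups of size $b$. If $P_1,P_2,P_3$ are functions of the respective groups, then by data processing
\begin{equation}\label{eq:indep}
\sum_i\HH(P_i\mid\zeta)-\HH(P_1,P_2,P_3\mid\zeta)\le3b(p_j-p_{j+3b})\le\kappa .
\end{equation}

\paragraph{Step 2: a sum that stops growing.} A \emph{level $i$ sum} is a sum $\sum_aw_ax_a$ over at most $2^i$ distinct indices $a>j$, with words of length at most $i$. Let $h_i$ be the largest entropy of such a sum given $\zeta$. These numbers are nondecreasing. For $i\le j_0$ they are at most $m_0cS$, because each block of the sum is an element of $T_x$. So some $i<j_0$ has $h_{i+1}\le h_i+\kappa$. Write $h=h_i$.

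Let $P,P',P''$ be a maximizing level $i$ sum, formed on the first, second and third group. Let $Q$ be either $P''$ or a single coordinate from the third group. For $A\in\cA$, both $P+P'$ and $P+AQ$ have level $i+1$. Hence
\begin{equation}\label{eq:stop}
\HH(P+P'\mid\zeta)\le h+\kappa,\qquad\HH(P+AQ\mid\zeta)\le h+\kappa .
\end{equation}
Put $\zeta'=(\zeta,P+P')$, and write $\HH'$ for entropy given $\zeta'$. From \eqref{eq:indep} and \eqref{eq:stop},
\begin{equation}\label{eq:joint}
\HH'(P,Q)=\HH(P,P',Q\mid\zeta)-\HH(P+P'\mid\zeta)\ge h+\HH(Q\mid\zeta)-2\kappa .
\end{equation}
In particular $\HH'(P\mid Q)\ge h-2\kappa$ and $\HH'(Q)\ge\HH(Q\mid\zeta)-2\kappa$.

\paragraph{Step 3: finding the subspace.} Apply Lemma~\ref{lem:bsg} to $P,P'$ for each value of $\zeta$. The average over $\zeta'$ of the resulting distance is at most $5\kappa$. Theorem~\ref{thm:pfr} then gives a subspace $W$, depending on $\zeta'$, such that $D=d[(P\mid\zeta');U_W]$ has $\E D\le55\kappa$.

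Let a bar denote reduction modulo $W$. For a fixed value of $\zeta'$ we have $D=\HH(\bar P)+\frac12(\dim W-\HH(P))$ and $\HH(P)\le\HH(\bar P)+\dim W$. It follows that
\begin{equation}\label{eq:close}
\HH(\bar P)\le2D,\qquad\dim W\le\HH(P)+2D,\qquad\dim\pr_uW\le cS+2D .
\end{equation}
For the last bound, use $\HH(P)\le\HH(\bar P)+\HH(\pr_uP)+\dim(W\cap\ker\pr_u)$ and $\HH(\pr_uP)\le cS$.

Next, $Q$ also lies in few cosets of $W$. Indeed,
\[ h+\kappa\ge\HH'(P+Q)\ge\HH'(\bar P+\bar Q)+\HH'(P\mid Q,\bar P)\ge\HH'(\bar Q)+\HH'(P\mid Q)-2\HH'(\bar P), \]
so $\HH'(\bar Q)=O(\kappa)$. Take $Q$ to be a single coordinate. It lies in $E_0$ and has $\HH'(Q)\ge\theta S/2-2\kappa$. Therefore
\begin{equation}\label{eq:top}
\E\dim(W\cap E_0)\ge\theta S/2-O(\kappa).
\end{equation}
Now take $Q=P''$. Given $\bar P$, $\bar Q$ and $P+AQ$, the pair $(P,Q)$ has at most $2^{\dim W-\partial_A(W)}$ possible values. By \eqref{eq:stop} and \eqref{eq:joint},
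\[ 2h-2\kappa\le O(\kappa)+(h+\kappa)+\E[\dim W-\partial_A(W)]. \]
By \eqref{eq:close}, $\E\dim W\le h+O(\kappa)$. So $\E\,\partial_A(W)=O(\kappa)$ for every $A\in\cA$.

Since $\dim E_0=O(S)$, \eqref{eq:top} shows that $\dim(W\cap E_0)\ge\theta S/4$ with probability bounded below independently of $\eta'$. Choose $\eta'$ small and apply Markov's inequality. For some value of $\zeta'$, this event holds together with $D\le S/4$ and $\E_A\partial_A(W)\le\eta S$. By \eqref{eq:close} and Lemma~\ref{lem:gap}, $\Phi$ is satisfiable.
\end{proof}

\subsection{Proofs of the main theorems}
Take $c>6/\eps$ and $\theta=\eps/2$. By Lemma~\ref{lem:sets}, in the NO case any $r^\eps$ of the sets have a union larger than $2^{cS}$. The construction takes time $2^{O(S)}$. By \eqref{eq:size}, this is $2^{O(N^{1-\del})}$ with $\del=1/(\mu+2)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be the $0/1$ incidence matrix, with one row for each of the $d_0$ elements and one column for each set. Let $h=\poly(S)$ bound the set sizes, and put $d=\lfloor2^{cS}/h\rfloor$. In the YES case, some $r$ columns have rank at most $2^{2S}\le d^\eps$. In the NO case, any $r^\eps$ columns have rank at least $d$. To see this, repeatedly pick one of them that covers a new element. This continues for at least $d$ steps and produces a triangular submatrix.

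It remains to compress to $d$ rows. Let $C(\lambda)$ be the $d\times d_0$ matrix with entries $\lambda^{ij}$, for $i\in[d]$ and $j\in[d_0]$. Let $B'$ consist of $d$ independent columns of $B$. After column operations, the last nonzero entries of its columns are in distinct rows $j_1<\dots<j_d$. By the rearrangement inequality, $\det(C(\lambda)B')$ has a nonzero term of degree $\sum_iij_i$. So this determinant is a nonzero integer polynomial, with coefficients at most $d!\,d_0^{\,d}$ in absolute value. The integer $\lambda=d!\,d_0^{\,d}+1$ is therefore not a root. Output $A=C(\lambda)B$ for this $\lambda$. Its entries have $2^{O(S)}$ bits, and it has $2^{O(S)}=d^{O(1)}$ columns.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pca}]
In the YES case the optimum is zero, so the algorithm must return a proper subspace containing at least $r^\eps$ columns exactly. In the NO case there is no such subspace. This decides 3SAT in time $2^{O(N^{1-\del})}$.
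\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
Name the elements by strings of $O(S)$ bits. By~\cite{GUV}, there is an explicit extractor for these strings with min-entropy $cS$, error $1/2$, seed length $O(\log S)$ and output length $\lfloor cS/2\rfloor$. Replace each element by its $\poly(S)$ images in the range of the extractor, which has size $n=2^{\lfloor cS/2\rfloor}$. In the YES case, the union has size at most $2^{2S}\poly(S)\le n^\eps$. In the NO case, more than $2^{cS}$ elements are covered, and their images cover at least half of the range.
\end{proof}

\appendix
\section{Windows force the dimension to be extreme}\label{app:quant}
We prove Lemma~\ref{lem:quant}. Dimensions are over $\F$. Suppose $\dim W>\rho s$. A product of $\mu$ windows has defect at most $\mu\eta s$ on $W$. Such products include the projection onto the monomials $x^\alpha$ with $\alpha$ in a box, and the restriction of a function to a box of points.

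\paragraph{A subspace of low degree.} Let $q=\lceil8\mu/\rho\rceil$. Split the exponents $[0,\ell)^\mu$ into $q^\mu$ boxes with sides at most $b=\lceil\ell/q\rceil$. The corresponding projections sum to the identity, so one of them, $\Pi$, has $\dim\Pi W\ge\rho s/q^\mu$. For small $\eta$, the space $W_0=W\cap\Pi W$ has dimension at least $\rho's$, where $\rho'=\rho/(2q^\mu)$. Choose a basis of $W_0$ with distinct leading monomials, and let $\Sigma$ be the set of their exponents.

\paragraph{A nonzero Wronskian.} Fix an integer $q'>\mu/\rho'$ and put $w=\lfloor\ell/q'\rfloor$. A nonzero polynomial with individual degrees less than $w$ has at most $\mu w\ell^{\mu-1}<|\Sigma|$ zeros in $(\F^*)^\mu$. So the matrix $(\gamma^{\langle j,\alpha\rangle})$, with rows $j\in[0,w)^\mu$ and columns $\alpha\in\Sigma$, has full row rank. Choose $w^\mu$ independent columns, and let $f$ run over the corresponding basis vectors. Consider the square matrix
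\[ M(x)=\big(f(\gamma^{j_1}x_1,\dots,\gamma^{j_\mu}x_\mu)\big)_{j,f}. \]
Its determinant is nonzero, as its leading coefficient is the chosen minor. After division by a monomial, the determinant has total degree at most $\mu bw^\mu$.

\paragraph{Counting zeros.} At each point of $(\F^*)^\mu$, the determinant vanishes with multiplicity at least the corank of $M(x)$. By the multiplicity form of the Schwartz--Zippel lemma~\cite{DKSS}, these multiplicities sum to at most the degree times $\ell^{\mu-1}$. So the average corank is at most $\mu bw^\mu/\ell\le\rho w^\mu/4$. Thus the restriction of $W$ to a random translate of the box of side $w$ has expected dimension at least $(1-\rho/4)w^\mu$.

Take $q'^\mu$ disjoint such boxes, and translate them all by the same random amount. For some translate, the restrictions $\Pi W$ have total dimension at least $(1-\rho/4)(q'w)^\mu$. Their sum is direct, and it lies in a space of dimension at most $\dim W+q'^\mu\mu\eta s$. For small $\eta$ and large $\ell$, this gives $\dim W\ge(1-\rho)s$. \qed

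\end{document}
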